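\documentclass[a4paper,11pt]{article}
\usepackage[top=3.2cm,bottom=3.2cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\bJ}{\bar J}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcounter{para}
\newcommand{\paranum}{\medskip\stepcounter{para}\textbf{\thepara.}\space}

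\title{\bf Domination of general spin systems by ferromagnets\\ via weak semiconvexity and reflection coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ding, Song and Sun proved that correlations in the Ising ferromagnet are strongest in zero external field. We show that the Ising ferromagnet is extremal in a much wider sense: it dominates every system with pair interactions of the same strength, whatever the spin space, the signs of the couplings and the fields. This determines the optimal form of Dobrushin's uniqueness theorem for pair interactions. On $\Z^d$, all nearest-neighbour systems of strength $\beta$ have at most one Gibbs measure if and only if $\beta$ does not exceed the critical value of the Ising model. On graphs of bounded degree, all systems with finitely many spin values mix rapidly up to the Ising tree threshold. We then treat unbounded vector spins with non-convex, non-symmetric potentials. They are dominated by the scalar ferromagnet built from the weak semiconvexity profiles of the potentials, and they satisfy a log-Sobolev inequality as long as this ferromagnet has bounded susceptibility. The proofs propagate a semiconvexity profile along Hamilton-Jacobi-Bellman (HJB) equations by reflection coupling, one site at a time, with boundary data supplied by an induction.
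\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\Lambda$ be a finite set. Each site $i\in\Lambda$ carries a Polish space $E_i$ and a non-zero finite measure $\rho_i$ on it, and each pair $\{i,j\}$ carries a bounded measurable function $\Psi_{ij}$. We study the Gibbs probability measure
\begin{equation}\label{eq:Gibbs}
\mu^\rho(\dd\sigma)\propto\exp\Big[\sum_{\{i,j\}}\Psi_{ij}(\sigma_i,\sigma_j)\Big]\prod_{i\in\Lambda}\rho_i(\dd\sigma_i).
\end{equation}
External fields and boundary conditions are included in $\rho$. The interaction is said to have \emph{strength at most $\bJ$}, for a symmetric non-negative matrix $\bJ$ with zero diagonal, if
\begin{equation}\label{eq:strength}
\Psi_{ij}(x,y)-\Psi_{ij}(x',y)-\Psi_{ij}(x,y')+\Psi_{ij}(x',y')\le 4\bJ_{ij}\qquad\text{for all }x,x',y,y'.
\end{equation}
Every interaction has such a bound, and \eqref{eq:strength} does not see one-body terms.

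\paranum\textbf{Domination by the Ising model.}
The basic example is the Ising ferromagnet on $\{-1,1\}^\Lambda$, with weights $\exp[\sum_{\{i,j\}}\bJ_{ij}\tau_i\tau_j+\sum_ih_i\tau_i]$. We write $\langle\cdot\rangle_h$ for its expectation, and $h_i=+\infty$ means that $\tau_i=1$. Ding, Song and Sun \cite{DSS23} proved that
\begin{equation}\label{eq:DSS}
\langle\tau_i\rangle_{g+h}-\langle\tau_i\rangle_{g-h}\le2\langle\tau_i\rangle_h,\qquad g\in\R^\Lambda,\quad h\in[0,\infty]^\Lambda .
\end{equation}
This inequality gives strong spatial mixing for the Ising model in any field, throughout the subcritical phase. It is also the key input in the log-Sobolev inequalities of Bauerschmidt and Dagallier for the near-critical Ising model \cite{BD24a} and the $\varphi^4$ measures \cite{BD24b}, see the survey \cite{BBD24}. These works concern scalar ferromagnets: the Ising model and its limits in the sense of \cite{SG73}. They leave open whether anything like \eqref{eq:DSS} holds for spins with more than two values, for vector spins, or for frustrated couplings, where the system has no monotonicity at all.

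Our first result answers this question for every system of the form \eqref{eq:Gibbs}. Two measures $\rho_i^+,\rho_i^-$ on $E_i$ are called \emph{$h_i$-close} if $e^{-2h_i}\rho_i^-\le c\rho_i^+\le e^{2h_i}\rho_i^-$ for some constant $c>0$. Any two measures are $\infty$-close. For a function $F$ of the configuration, $\delta_i(F)$ is the supremum of $|F(\sigma)-F(\sigma')|$ over pairs that differ only at $i$.

\begin{theorem}[Domination by the Ising model]\label{thm:Ising}
Let $\Psi$ have strength at most $\bJ$, let $h\in[0,\infty]^\Lambda$, and let $\rho_i^+,\rho_i^-$ be $h_i$-close for every $i$. Then, for every bounded measurable $F$,
\begin{equation}\label{eq:mainIsing}
\mu^{\rho^+}(F)-\mu^{\rho^-}(F)\le\sum_{i\in\Lambda}\delta_i(F)\,\langle\tau_i\rangle_h .
\end{equation}
\end{theorem}

Equality holds for the Ising model with fields $\pm h$ and $F=\tau_i$. Taking fields $g\pm h$ instead, we recover \eqref{eq:DSS}.

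\paranum\textbf{The optimal uniqueness condition.}
Dobrushin's theorem \cite{Dob68} is the standard criterion for the absence of phase transitions in general systems. In terms of \eqref{eq:strength}, it requires $\sup_i\sum_j\tanh\bJ_{ij}<1$. Simon \cite{Sim79} showed that its constant is optimal in the mean-field limit. On a given lattice, however, it stops short of the phase transition of the Ising model. For nearest-neighbour interactions of strength $\beta$ on $\Z^2$, it requires $\beta<0.255\ldots$, while the Ising transition is at $0.440\ldots$. Disagreement percolation \cite{BM94} and finite-size conditions \cite{DS87} do better for particular models. To our knowledge, the exact threshold for the whole class was unknown in every dimension $d\ge2$.

Let $\beta_c(d)$ be the critical inverse temperature of the Ising model on $\Z^d$. For a system on $\Z^d$, let $\mu_\Lambda^\eta$ be the Gibbs measure in $\Lambda$ with boundary condition $\eta$.

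\begin{corollary}[Uniqueness and mixing]\label{cor:Zd}
Consider any nearest-neighbour system on $\Z^d$, $d\ge2$, of strength at most $\beta$ on each edge. No translation invariance is assumed.
\begin{itemize}
\item If $\beta\le\beta_c(d)$, there is at most one infinite-volume Gibbs measure.
\item If $\beta<\beta_c(d)$, there are $C,c>0$, depending only on $(\beta,d)$, with the following property. For all finite sets $A\subset\Lambda$ and all $\eta,\eta'$ that differ at a single site $y\notin\Lambda$, the marginals of $\mu_\Lambda^\eta$ and $\mu_\Lambda^{\eta'}$ on $A$ are at total variation distance at most $C\sum_{i\in A}e^{-c|i-y|}$.
\end{itemize}
\end{corollary}

Both thresholds are optimal, because the Ising model belongs to the class.

\paranum\textbf{Unbounded spins and weak semiconvexity.}
We now take $\sigma_i\in\R^N$ and, for fields $a\in(\R^N)^\Lambda$,
\begin{equation}\label{eq:GibbsV}
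\mu_a(\dd\sigma)\propto\exp\Big[\sum_{\{i,j\}}\sigma_i\cdot J_{ij}\sigma_j-\sum_iV_i(\sigma_i)+\sum_ia_i\cdot\sigma_i\Big]\dd\sigma .
\end{equation}
The matrices $J_{ij}=J_{ji}^\top$ are arbitrary, with $J_{ii}=0$ and operator norms $\|J_{ij}\|\le\bJ_{ij}$. We write $J$ for the block matrix they form, so that $\|J\|\le\|\bJ\|$. A potential is called \emph{admissible} if it is $C^1$ and is the sum of a $k$-convex function, for some $k>\|\bJ\|$, and of a Lipschitz function with Lipschitz gradient. This only restricts non-convexity at infinity, and it allows for wells of any number and depth.

As in Chaintron, Conforti and Eichinger \cite{CCE25}, we measure the convexity of $V$ by its weak semiconvexity profile
\[
\kappa_V(r):=r^{-2}\inf_{|x-y|=r}\langle\nabla V(x)-\nabla V(y),x-y\rangle,\qquad r>0 .
\]

\begin{definition}[Model potential]\label{def:model}
An even function $\bar V:\R\to\R$ is a \emph{model} for $V:\R^N\to\R$ if $\bar V'(z)\le z\,\kappa_V(2z)$ for every $z>0$.
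\end{definition}

Given models $\bar V_i$, the \emph{model ferromagnet} is the system \eqref{eq:GibbsV} with $N=1$, couplings $\bJ$ and potentials $\bar V_i$. We again denote its spins by $\tau_i$, and its expectation in the field $h$ by $\langle\cdot\rangle_h$.

\begin{theorem}[Domination by the profile]\label{thm:profile}
For each $i$, let $\bar V_i$ be a model for $V_i$, both being admissible. Let $a,b\in(\R^N)^\Lambda$ and $h\in[0,\infty)^\Lambda$ satisfy $|a_i-b_i|\le2h_i$. If $|F(\sigma)-F(\sigma')|\le\sum_ic_i|\sigma_i-\sigma_i'|$ for some constants $c_i\ge0$, then
\begin{equation}\label{eq:mainV}
\mu_a(F)-\mu_b(F)\le2\sum_{i\in\Lambda}c_i\,\langle\tau_i\rangle_h .
\end{equation}
\end{theorem}

An even scalar potential is its own model exactly when $V'$ is convex on $[0,\infty)$, see Section \ref{ssec:ex}. This is the class of Ellis, Monroe and Newman \cite{EMN76}, and Theorem \ref{thm:profile} extends \eqref{eq:DSS} to it. We recall a recent announcement covering this scalar, even, ferromagnetic case. We could not consult it, and we claim no priority for that case. Theorem \ref{thm:profile} requires none of these three restrictions.

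\paranum\textbf{Covariances and functional inequalities.}
Differentiating at $h=0$ gives bounds that are uniform in the fields.

\begin{corollary}[Covariances]\label{cor:cov}
In the setting of Theorem \ref{thm:Ising}, for every $\rho$ and all bounded measurable $f,g$,
\[
|\Cov_{\mu^\rho}(f(\sigma_i),g(\sigma_j))|\le\tfrac14\osc(f)\osc(g)\,\langle\tau_i\tau_j\rangle_0 .
\]
In the setting of Theorem \ref{thm:profile}, $\|\Cov_{\mu_a}(\sigma_i,\sigma_j)\|\le\langle\tau_i\tau_j\rangle_0$ for every $a$.
\end{corollary}

Let $\chi:=\max_i\sum_j\langle\tau_i\tau_j\rangle_0$ be the susceptibility of the dominating ferromagnet. Let $\Ent_i$ denote entropy with respect to the conditional law of $\sigma_i$ given the other spins. The method of \cite{BD24a,CE22} turns Corollary \ref{cor:cov} into the following statement.

\begin{corollary}[Tensorisation of entropy]\label{cor:ent}
Let $\mu$ be either the measure $\mu_a$ of Theorem \ref{thm:profile}, or a measure \eqref{eq:Gibbs} of strength at most $\bJ$ with $E_i\subset\R^N$ of diameter at most $2$ and $\Psi_{ij}(x,y)=x\cdot J_{ij}y$. Then, for every bounded positive $f$,
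\begin{equation}\label{eq:AT}
\Ent_\mu(f)\le e^{2\|J\|\chi}\sum_{i\in\Lambda}\mu[\Ent_i(f)] .
\end{equation}
In the first case, $\mu$ satisfies a log-Sobolev inequality. Its constant depends only on $\|J\|\chi$, on $k$ and on the largest Lipschitz constant in the decompositions of the $V_i$.
\end{corollary}

\begin{corollary}[Glauber dynamics]\label{cor:Glauber}
Consider a system with at most $q$ spin values on a graph of maximal degree $\Delta$, of strength at most $\beta$ on each edge. If $(\Delta-1)\tanh\beta<1$, then the Glauber dynamics mixes in at most $C|\Lambda|\log(2+\log\mu_{\min}^{-1})$ steps. Here $\mu_{\min}$ is the smallest positive probability of a configuration, and $C=C(q,\Delta,\beta)$.
\end{corollary}

For bounded fields this is $O(|\Lambda|\log|\Lambda|)$. The threshold cannot be improved: for $\Delta\ge3$, approximate counting is hard beyond it already for the antiferromagnetic Ising model \cite{SS14}. For $q=2$, the threshold is reached in \cite{MS13,CLV21}, using Weitz's reduction to trees \cite{Wei06}. No such reduction is available for $q\ge3$, and trees need not be extremal for a given multi-spin model \cite{Sly08}. Corollary \ref{cor:Glauber} bypasses this obstacle by comparing with the Ising model on the same graph.

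\medskip

\textbf{Profiles on a product space.}
The main idea of \cite{CCE25}, building on \cite{Con24}, is to couple two characteristics of an HJB equation by reflection \cite{LR86}. A lower bound on $\kappa$ is then propagated by a one-dimensional viscous Burgers equation. The two-point maximum principle of \cite{AC11} is an elliptic relative of this idea. Applied directly in $(\R^N)^\Lambda$, it gives bounds that deteriorate with $|\Lambda|$, because a sum of $|\Lambda|$ double wells has a negative profile up to distances of order $|\Lambda|^{1/2}$.

We read \eqref{eq:DSS} as a profile inequality with one radial variable per site: it bounds the increments of the gradient of the free energy by their values at the symmetric point. We then run the HJB flow at a single site. The other sites make the two characteristics solve different equations, so the usual boundary condition on the diagonal is lost. An induction restores it, because meeting on the diagonal removes one site from the support of $h$. The double induction, on the number of sites and on the size of this support, follows the scheme of \cite{DSS23}.

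\medskip

\textbf{Outline of the article.}
Section \ref{ssec:onesite} states the two one-site comparison results on which everything rests. Section \ref{ssec:ex} contains examples and comparisons with known conditions. The results above are proved in Section \ref{ssec:proofs}, and Section \ref{ssec:strategy} describes the underlying coupling. The one-site results are proved in Section \ref{sec:proofs}. Appendix \ref{app} collects regularity estimates.

Our thresholds are optimal for the classes considered, but usually not for an individual model with many components. Reaching the critical point of the zero-field Potts or $O(N)$ model would require a finer comparison. Many-body interactions and hard constraints are also left open.

\section{One-site comparison results and consequences}\label{sec:main}

\subsection{Weak semiconvexity for a pair of HJB equations}\label{ssec:onesite}

Fix $S>0$. We consider an HJB equation together with its linearisation,
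\begin{equation}\label{eq:HJB}
\partial_s\Phi=\tfrac12\Delta\Phi-\tfrac12|\nabla\Phi|^2,\qquad\partial_sO=\tfrac12\Delta O-\nabla\Phi\cdot\nabla O,\qquad 0<s\le S .
\end{equation}

\begin{assumption}[Regularity]\label{ass:reg}
The pair $(\Phi,O)$ is smooth for $s>0$ and solves \eqref{eq:HJB}. The functions $\nabla\Phi$ and $O$ extend continuously to $s=0$. The Hessian $\nabla^2\Phi$ is bounded, and $|O_s(x)|\le C(1+|x|)$.
\end{assumption}

For $x\ne y$ in $\R^N$, we write $r:=|x-y|/2$ and $e:=(x-y)/|x-y|$.

\begin{theorem}[Propagation with data on the diagonal]\label{thm:HJB}
Let $(\Phi^+,O^+)$ and $(\Phi^-,O^-)$ satisfy Assumption \ref{ass:reg} on $\R^N$. Let $(\bar\Phi,\bar O)$ satisfy it on $\R$, with each $\bar O_s$ non-decreasing. Assume that, for all $s\in(0,S]$ and $x\in\R^N$,
\begin{equation}\label{eq:diag}
\tfrac12|\nabla\Phi_s^+(x)-\nabla\Phi_s^-(x)|\le-\bar\Phi_s'(0),\qquad\tfrac12[O_s^+(x)-O_s^-(x)]\le\bar O_s(0).
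\end{equation}
If the inequalities
\begin{equation}\label{eq:twopoint}
\tfrac12\langle\nabla\Phi_s^+(x)-\nabla\Phi_s^-(y),e\rangle\ge\bar\Phi_s'(r),\qquad\tfrac12[O_s^+(x)-O_s^-(y)]\le\bar O_s(r)
\end{equation}
hold for all $x\ne y$ at $s=0$, then they hold for all $x\ne y$ and all $s\in[0,S]$.
\end{theorem}

When $\Phi^+=\Phi^-$, the first inequality in \eqref{eq:twopoint} is an isotropic case of the propagation theorem of \cite[Section 2.1]{CCE25}.

For a variable with two values, the flow can be replaced by one explicit step. Let $\nu^+_1,\nu^+_{-1},\nu^-_1,\nu^-_{-1}$ be non-zero finite measures on a common space. A hat denotes normalisation to a probability measure. For $g\in\R$, let $\mu_g^\pm$ be the normalisation of $e^g\nu_1^\pm+e^{-g}\nu^\pm_{-1}$, and let $p^\pm(g)$ be the weight of $\hat\nu_1^\pm$ in this mixture.

\begin{proposition}[Two-valued step]\label{pro:two}
Let $m\in[0,1)$, and assume that $p^+(g)-p^-(g)\le m$ for every $g\in\R$. Then, for every $u>0$, there exist $g\in[-u,u]$ and $t\ge0$ such that
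\begin{equation}\label{eq:mixture}
\mu_u^+=(1-t)\mu_g^++t\,\hat\nu_1^+,\qquad\mu_{-u}^-=(1-t)\mu_g^-+t\,\hat\nu_{-1}^-,
\end{equation}
and
\begin{equation}\label{eq:tbar}
t\le\bar t:=\frac{1-e^{-2u}}{1+e^{-2u}\frac{1-m}{1+m}} .
\end{equation}
\end{proposition}

Proposition \ref{pro:two} plays the role of the interpolation between zero and infinite field in \cite{DSS23}. Since it is a decomposition of measures, it applies to a two-valued label attached to an arbitrary spin.

\subsection{Examples and explicit model potentials}\label{ssec:ex}

\textbf{Potts models.}
For $\Psi_{ij}(x,y)=\beta\mathbf 1_{x=y}$, with $\beta$ of either sign, \eqref{eq:strength} holds with $\bJ_{ij}=|\beta|/2$. Hence the $q$-state Potts model in arbitrary site-dependent fields mixes as soon as the two-state model does. On $\Z^2$, this means $|\beta|<\log(1+\sqrt2)$ for every $q$. No better bound holds for all $\rho$, since $\rho_i$ may charge only two colours.

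\medskip

\textbf{Spin glasses and bounded vector spins.}
If $E_i\subset\R^N$ has diameter at most $2$ and $\Psi_{ij}(x,y)=x\cdot J_{ij}y$, the left side of \eqref{eq:strength} equals $(x-x')\cdot J_{ij}(y-y')$. So $\bJ_{ij}=\|J_{ij}\|$ is suitable. This covers Ising spin glasses, and $O(N)$ models with any fields and anisotropies. For Ising spin glasses in zero field, the comparison of uniqueness with the ferromagnet $|J|$ is due to Newman \cite{New94}. The spectral condition of \cite{BB19} is of a different nature. It is better than ours for mean-field spin glasses, and for uniform spins on a sphere of large dimension.

\medskip

\textbf{Potentials that are their own model.}
Let $U$ be even and $C^1$ on $\R$. If $U$ is its own model, then testing the points $x\ge0$ and $-y\le0$ gives $U'(x)+U'(y)\ge2U'(\frac{x+y}2)$. So $U'$ is convex on $[0,\infty)$.

Conversely, assume that $U'$ is convex on $[0,\infty)$. Then $U$ is a model for $V(x):=U(|x|)$ in every dimension $N$. To see this, note that $w(z):=U'(z)/z$ is non-decreasing and $\nabla V(x)=w(|x|)x$. Put $\alpha:=\langle x,e\rangle$ and $\alpha':=\langle y,e\rangle$, so that $\alpha-\alpha'=2r$. We need $\alpha w(|x|)-\alpha'w(|y|)\ge2U'(r)$.
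\begin{itemize}
\item If $\alpha'\le0\le\alpha$, the left side is at least $U'(\alpha)+U'(|\alpha'|)\ge2U'(r)$.
\item If $\alpha'>0$, then $|x|\ge|y|$ and $|x|\ge2r$, so the left side is at least $2rw(|x|)\ge2U'(r)$. The case $\alpha<0$ is symmetric.
\end{itemize}
Assume moreover that $U$ is $C^2$ with $U''(\infty)>k>\|\bJ\|$. Splitting $U''=\max(U'',k)+\min(U''-k,0)$ shows that $U$ and $V$ are admissible. Thus the $N$-component $|\varphi|^4$ lattice model, with any fields and any signs of the couplings, is dominated by the scalar zero-field $\varphi^4$ ferromagnet.

\medskip

\textbf{Non-symmetric perturbations.}
With $U$ as above, let $V(x)=U(|x|)+W(x)$, where $W$ is $L$-Lipschitz and $\nabla W$ is $A$-Lipschitz. An admissible model is then given by
\[
\bar V'(z)=U'(z)-\min(Az,L),\qquad z\ge0 .
\]
The resulting condition does not depend on $N$, and $W$ may vary from site to site.

\subsection{Proofs of the results of the introduction}\label{ssec:proofs}

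We use two classical facts about the dominating ferromagnets, see \cite[Chapter 4]{GJ87}. By the FKG inequality, $\langle\tau_i\rangle_h$ is non-decreasing in each $h_j$. By Griffiths' inequalities, $\langle\tau_i\tau_j\rangle_0$ is non-negative and non-decreasing in $\bJ$, and it does not increase when positive quadratic terms are added to the $\bar V_i$. By symmetry, $\langle\tau_i\rangle_0=0$.

\begin{proof}[Proof of Theorem \ref{thm:Ising}]
We use induction on $|\Lambda|$, over all spin spaces and all systems. The empty set is trivial. Let $M(h)$ denote the right side of \eqref{eq:mainIsing}, which is non-decreasing in $h$.

\medskip

\emph{\textbf{Step 1.} An infinite entry.}
Suppose that $h_v=\infty$ for some $v$. Condition the first system on $\sigma_v=x$ and the second on $\sigma_v=y$. We get two systems on $\Lambda\setminus\{v\}$, with single-site measures $e^{\Psi_{iv}(\cdot,x)}\rho_i^+$ and $e^{\Psi_{iv}(\cdot,y)}\rho_i^-$. By \eqref{eq:strength}, these are $(h_i+\bJ_{iv})$-close. The Ising model with $\tau_v=1$ has exactly the fields $h_i+\bJ_{iv}$. Replacing $F(y,\cdot)$ by $F(x,\cdot)$ costs at most $\delta_v(F)$. By the induction hypothesis, the two conditional expectations of $F$ therefore differ by at most
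\[
\delta_v(F)+\sum_{i\ne v}\delta_i(F)\langle\tau_i\rangle_h=M(h).
\]
Averaging over $x$ and $y$ gives \eqref{eq:mainIsing}.

\medskip

\emph{\textbf{Step 2.} Attaching a label.}
For finite $h$, we use a second induction, on the number of non-zero entries. If $h=0$, both sides vanish. Otherwise, fix $v$ with $u:=h_v>0$. Let $h^0$ and $h^\infty$ be obtained from $h$ by setting this entry to $0$ and to $\infty$.

Multiplying $\rho_v^+$ by a constant, we may assume that $e^{-2u}\rho_v^-\le\rho_v^+\le e^{2u}\rho_v^-$. The measures
\[
\lambda_1:=\frac{e^u\rho_v^+-e^{-u}\rho_v^-}{2\sinh2u},\qquad\lambda_{-1}:=\frac{e^u\rho_v^--e^{-u}\rho_v^+}{2\sinh2u}
\]
are then non-negative, and $\rho_v^\pm=e^{\pm u}\lambda_1+e^{\mp u}\lambda_{-1}$. If one of them vanishes, then $\rho_v^+$ and $\rho_v^-$ are proportional, and the second induction gives the bound $M(h^0)\le M(h)$. So we assume that neither vanishes.

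Replace $E_v$ by $E_v\times\{-1,1\}$, and call the second coordinate the label. The functions $\Psi$ and $F$ ignore the label, so $\bJ$ and the $\delta_i(F)$ are unchanged. For $\ell=\pm1$, let $\nu_\ell^\pm$ be the unnormalised measure \eqref{eq:Gibbs} with $\rho_i^\pm$ at the sites $i\ne v$ and $\lambda_\ell\otimes\delta_\ell$ at $v$. In the notation of Proposition \ref{pro:two},
\[
\mu^{\rho^+}(F)=\mu_u^+(F),\qquad\mu^{\rho^-}(F)=\mu_{-u}^-(F).
\]

\emph{\textbf{Step 3.} Decomposition.}
For every $g\in\R$, the systems $\mu_g^+$ and $\mu_g^-$ have the same single-site measure at $v$. The second induction hypothesis thus applies to them, with $h^0$. We use it for $F$, and for the indicator that the label equals $1$:
\[
\mu_g^+(F)-\mu_g^-(F)\le M(h^0),\qquad p^+(g)-p^-(g)\le m:=\langle\tau_v\rangle_{h^0}\in[0,1).
\]
Step 1 gives $\hat\nu_1^+(F)-\hat\nu_{-1}^-(F)\le M(h^\infty)$. By Proposition \ref{pro:two} and $M(h^0)\le M(h^\infty)$,
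\[
\mu^{\rho^+}(F)-\mu^{\rho^-}(F)\le(1-t)M(h^0)+tM(h^\infty)\le(1-\bar t)M(h^0)+\bar tM(h^\infty).
\]
Finally, $e^{u\tau_v}=e^{-u}+(e^u-e^{-u})\mathbf 1_{\tau_v=1}$, and $\tau_v=1$ has probability $(1+m)/2$ in the field $h^0$. Hence $\langle\cdot\rangle_h$ is a mixture of $\langle\cdot\rangle_{h^0}$ and $\langle\cdot\rangle_{h^\infty}$, in which the latter has weight
\[
\frac{(e^u-e^{-u})(1+m)}{e^u(1+m)+e^{-u}(1-m)}=\bar t .
\]
The last bound is therefore equal to $M(h)$.
\end{proof}

\begin{rem}[Coupling form]
For finite spin spaces, there is a single coupling $\pi$ of $\mu^{\rho^+}$ and $\mu^{\rho^-}$ with $\pi(\sigma_i\ne\sigma_i')\le\langle\tau_i\rangle_h$ for all $i$. Otherwise, by separation of convex sets, there would be weights $c_i\ge0$ for which the transport cost associated with $\sum_ic_i\mathbf 1_{\sigma_i\ne\sigma_i'}$ exceeds $\sum_ic_i\langle\tau_i\rangle_h$. By Kantorovich duality, this contradicts \eqref{eq:mainIsing}.
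\end{rem}

\begin{proof}[Proof of Corollary \ref{cor:Zd}]
Two boundary conditions produce single-site measures that are $h_i$-close, where $h_i$ is $\beta$ times the number of neighbours of $i$ outside $\Lambda$ at which they differ.

For arbitrary $\eta,\eta'$ and a bounded local function $F$, Theorem \ref{thm:Ising} bounds $\mu_\Lambda^\eta(F)-\mu_\Lambda^{\eta'}(F)$ by $\sum_i\delta_i(F)\langle\tau_i\rangle_\Lambda^+$, where the Ising model has plus boundary conditions. For $\beta\le\beta_c(d)$, each $\langle\tau_i\rangle_\Lambda^+$ tends to $0$ as $\Lambda\uparrow\Z^d$. At the critical point, this is \cite{Yan52} for $d=2$ and \cite{ADS15} for $d\ge3$. Every Gibbs measure is a mixture of the $\mu_\Lambda^\eta$, so uniqueness follows.

If $\eta$ and $\eta'$ differ only at $y$, spin-flip symmetry gives $\langle\tau_i\rangle_h=\langle\tau_i\tau_y\rangle_0$ for the free Ising model on $\Lambda\cup\{y\}$. For $\beta<\beta_c(d)$, this is at most $Ce^{-c|i-y|}$, by Griffiths' inequality and \cite{ABF87}. We conclude by taking for $F$ the indicator of an event depending on the spins in $A$.
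\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:profile}]
By Lemma \ref{lem:Moreau}, we may assume that all $\nabla V_i$ and $\bar V_i'$ are Lipschitz. Within this class of systems, we use induction on $|\Lambda|$, and then on the number of non-zero entries of $h$. The case $h=0$ is trivial. Fix $v$ with $h_v>0$.

\medskip

\emph{\textbf{Step 1.} The flow at the site $v$.}
Choose $S$ so large that $k-1/S>\|\bJ\|$, where $k$ is the smallest convexity constant of the potentials. Set
\[
V^\circ(\xi):=V_v(\xi)-\frac{|\xi|^2}{2S},\qquad\bar V^\circ(z):=\bar V_v(z)-\frac{z^2}{2S}.
\]
For $s\in(0,S]$ and $x\in\R^N$, let $\mu^+_{s,x}$ be the system with fields $a_i$ at the sites $i\ne v$, and with total one-body energy $V^\circ(\sigma_v)+|\sigma_v-x|^2/(2s)$ at $v$. Define $\mu^-_{s,x}$ in the same way from $b$. Define $\bar\mu_{s,z}$, for $z\in\R$, from the model ferromagnet, the fields $h_i$ and $\bar V^\circ$. Then $\mu^+_{S,Sa_v}=\mu_a$, $\mu^-_{S,Sb_v}=\mu_b$, and $\bar\mu_{S,Sh_v}$ is the model in the field $h$.

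Let $Z^+(\xi)$ be the partition function on $\Lambda\setminus\{v\}$ with fields $a_i+J_{iv}\xi$. With $\gamma_s$ the centred Gaussian density of covariance $s\Id$, put
\[
H^+:=V^\circ-\log Z^+,\qquad\Phi_s^+:=-\log\big(\gamma_s*e^{-H^+}\big),\qquad O_s^+(x):=\mu^+_{s,x}(F).
\]
Define $H^-,\Phi^-,O^-$ and $\bar H,\bar\Phi$ likewise, and put $\bar O_s(z):=\sum_ic_i\bar\mu_{s,z}(\tau_i)$. By Lemma \ref{lem:reg}, the three pairs satisfy Assumption \ref{ass:reg}. Moreover, $\nabla\Phi_0^\pm=\nabla H^\pm$, and $O_0^\pm(x)$ is the conditional expectation of $F$ given $\sigma_v=x$. Differentiating the convolution gives
\begin{equation}\label{eq:mean}
s\nabla\Phi_s^\pm(x)=x-\mu^\pm_{s,x}(\sigma_v),\qquad s\bar\Phi_s'(z)=z-\bar\mu_{s,z}(\tau_v).
\end{equation}
The function $\bar O_s$ is non-decreasing by the FKG inequality.

\medskip

\emph{\textbf{Step 2.} Initial data.}
Fix $x\ne y$. Consider the system on $\Lambda\setminus\{v\}$ with fields $a_i+J_{iv}x$, and the one with fields $b_i+J_{iv}y$. Call their laws $\pi^+$ and $\pi^-$. The fields differ by at most $2h_i'$, where $h_i':=h_i+\bJ_{iv}r$. The first induction hypothesis, applied to $G(\sigma):=\sum_{i\ne v}\langle e,J_{vi}\sigma_i\rangle$, gives
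\[
\tfrac12\langle\nabla\log Z^+(x)-\nabla\log Z^-(y),e\rangle=\tfrac12[\pi^+(G)-\pi^-(G)]\le\sum_{i\ne v}\bJ_{vi}\langle\tau_i\rangle_{h'} ,
\]
where the last expectation refers to the model on $\Lambda\setminus\{v\}$. Since $\bar V^\circ$ is a model for $V^\circ$,
\[
\tfrac12\langle\nabla H^+(x)-\nabla H^-(y),e\rangle\ge(\bar V^\circ)'(r)-\sum_{i\ne v}\bJ_{vi}\langle\tau_i\rangle_{h'}=\bar H'(r).
\]
Next, $|F(x,\cdot)-F(y,\cdot)|\le2c_vr$. The same induction hypothesis, applied to $F(x,\cdot)$, gives
\[
\tfrac12[O_0^+(x)-O_0^-(y)]\le c_vr+\sum_{i\ne v}c_i\langle\tau_i\rangle_{h'}=\bar O_0(r).
\]
So \eqref{eq:twopoint} holds at $s=0$.

\medskip

\emph{\textbf{Step 3.} Data on the diagonal.}
Let $s\in(0,S]$. At the site $v$, both $\mu^+_{s,x}$ and $\mu^-_{s,x}$ have the field $x/s$ and the potential $V_v+\frac12(s^{-1}-S^{-1})|\cdot|^2$. This potential is admissible, and the potential of $\bar\mu_{s,0}$ at $v$ is an admissible model for it. The measure $\bar\mu_{s,0}$ has zero field at $v$, so the second induction hypothesis applies.

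Applied to $F$, it gives the second inequality in \eqref{eq:diag}. Applied to $\langle\theta,\sigma_v\rangle$ for all unit vectors $\theta$, it gives
\[
\tfrac12|\mu^+_{s,x}(\sigma_v)-\mu^-_{s,x}(\sigma_v)|\le\bar\mu_{s,0}(\tau_v).
\]
By \eqref{eq:mean}, this is the first inequality in \eqref{eq:diag}.

\medskip

\emph{\textbf{Step 4.} Conclusion.}
By Theorem \ref{thm:HJB}, or by \eqref{eq:diag} if $a_v=b_v$,
\[
\mu_a(F)-\mu_b(F)=O_S^+(Sa_v)-O_S^-(Sb_v)\le2\bar O_S\big(\tfrac S2|a_v-b_v|\big)\le2\bar O_S(Sh_v).
\]
This is \eqref{eq:mainV}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cov}]
The measures $e^{\pm\varepsilon g}\rho_j$ are $\frac\varepsilon2\osc(g)$-close. We apply Theorem \ref{thm:Ising} to them, with $F=\pm f(\sigma_i)$, and differentiate at $\varepsilon=0$. This gives $2|\Cov(f(\sigma_i),g(\sigma_j))|\le\frac12\osc(f)\osc(g)\langle\tau_i\tau_j\rangle_0$. The second claim follows in the same way from Theorem \ref{thm:profile}, with fields $a_j\pm\varepsilon\theta'$ at $j$ and $F=\langle\theta,\sigma_i\rangle$, for unit vectors $\theta,\theta'$.
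\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ent}]
We follow \cite{BD24a,CE22}. The matrix $Q:=J+\|J\|\Id$ satisfies $0\le Q\le2\|J\|\Id$. Stochastic localisation driven by $Q$ produces a martingale of probability measures
\[
\mu_t\propto\exp\big[A_t\cdot\sigma-\tfrac t2\sigma\cdot Q\sigma\big]\mu,\qquad0\le t\le1,
\]
with $\mu_0=\mu$ and random fields $A_t$. Let $B_t$ be the difference between the barycentres of $f\mu_t/\mu_t(f)$ and $\mu_t$. It\^o's formula gives
\[
\frac{\dd}{\dd t}\E[\Ent_{\mu_t}(f)]=-\tfrac12\E\big[\mu_t(f)\,B_t\cdot QB_t\big].
\]
The measure $\mu_t$ has couplings $(1-t)J$, and an additional one-body energy $\frac t2\|J\||\sigma_i|^2$. By Corollary \ref{cor:cov} and Griffiths' inequalities, every exponential tilt of $\mu_t$ has covariance at most $\chi\Id$. The centred log-Laplace transform of $\mu_t$ is therefore at most $\chi|\cdot|^2/2$. By duality, $\mu_t(f)|B_t|^2\le2\chi\Ent_{\mu_t}(f)$. Gr\"onwall's lemma yields
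\[
\Ent_\mu(f)\le e^{2\|J\|\chi}\,\E[\Ent_{\mu_1}(f)].
\]
Since $\mu_1$ is a product measure, its entropy tensorises. Recall that $\Ent_\pi(f)=\inf_{c>0}\pi[f\log(f/c)-f+c]$. At the site $i$, we choose for $c$ the conditional expectation $f_i$ of $f$ under $\mu$ given the other spins. Thus
\[
\Ent_{\mu_1}(f)\le\sum_i\mu_1[f\log(f/f_i)-f+f_i].
\]
Taking expectations and using $\E[\mu_1]=\mu$ proves \eqref{eq:AT}.

In the setting of Theorem \ref{thm:profile}, each conditional law of $\sigma_i$ is a log-Lipschitz perturbation of a $k$-log-concave measure. Such a measure satisfies a log-Sobolev inequality whose constant depends only on $k$ and on the Lipschitz constant \cite{AS94,BP25}. Inserting this into \eqref{eq:AT} gives the last claim.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Glauber}]
Moving one-body terms into $\rho$, we may assume that $|\Psi_{ij}|\le4\beta$. Represent the spin values by the basis vectors of $\R^q$, multiplied by $\sqrt2$. The interaction is then bilinear, with $\|J\|\le2q\Delta\beta$. Fisher's bound by self-avoiding walks \cite{Fis67} gives
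\[
\chi\le1+\frac{\Delta\tanh\beta}{1-(\Delta-1)\tanh\beta}.
\]
So \eqref{eq:AT} holds with a constant $C(q,\Delta,\beta)$. Each step of the Glauber dynamics then contracts relative entropy by the factor $1-1/(C|\Lambda|)$, see \cite{CLV21}. The initial relative entropy is at most $\log\mu_{\min}^{-1}$, and Pinsker's inequality concludes.
\end{proof}

\subsection{The coupling behind the proofs}\label{ssec:strategy}

This subsection is not used in the proofs. The characteristics of \eqref{eq:HJB} for $\Phi^\pm$ are the diffusions
\[
\dd X_t=-\nabla\Phi^+_{S-t}(X_t)\,\dd t+\dd B_t,\qquad\dd Y_t=-\nabla\Phi^-_{S-t}(Y_t)\,\dd t+\dd\hat B_t .
\]
Along them, the measures $\mu^+_{S-t,X_t}$ and $\mu^-_{S-t,Y_t}$ are martingales, which gradually reveal the spin at $v$. We take for $\hat B$ the reflection of $B$ in the direction of $X_t-Y_t$. The first inequality in \eqref{eq:twopoint} says that $|X_t-Y_t|/2$ has a smaller drift than the characteristic of the model ferromagnet, and the two have the same noise.

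Either the processes meet, and the site $v$ no longer carries a difference of fields. Or they do not meet, and at time $S$ the site $v$ is frozen in both systems and can be removed. These are the two induction hypotheses. The two terms in \eqref{eq:mixture} express the same alternative for a two-valued label.

\section{Proof of the one-site comparison results}\label{sec:proofs}

In the setting of Theorem \ref{thm:HJB}, fix $x\ne y$ and complete $e$ into an orthonormal basis $e_1,\dots,e_{N-1},e$. The generator of the reflection coupling acts on functions of $(x,y)$ by
\[
\cL:=\tfrac12\sum_{l<N}\partial^2_{(e_l,e_l)}+\tfrac12\partial^2_{(e,-e)}-\nabla\Phi_s^+(x)\cdot\nabla_x-\nabla\Phi_s^-(y)\cdot\nabla_y ,
\]
where $\partial^2_w$ is the second derivative along the straight line with velocity $w\in\R^{2N}$.

\begin{lemma}[Maximum principle]\label{lem:max}
Let $w$ be continuous on $[0,S]\times\{x\ne y\}$, smooth for $s>0$, with at most linear growth. Assume that $w\ge0$ at $s=0$, and that $\liminf w\ge0$ at every point of $[0,S]\times\{x=y\}$. If $(\partial_s-\cL+c)w\ge0$ for a bounded function $c$, then $w\ge0$.
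\end{lemma}

\begin{proof}
Let $\psi:=1+|x|^2+|y|^2$. The drifts have linear growth, so $\cL\psi\le C\psi$ for some $C\ge0$. Fix $A>C+\sup|c|$ and $\varepsilon>0$. The function $\tilde w:=e^{-As}w+\varepsilon\psi$ satisfies $(\partial_s-\cL+c+A)\tilde w>0$.

If $\tilde w$ took a negative value, it would attain a negative minimum at a point with $s>0$ and $x\ne y$. At this point $\partial_s\tilde w\le0$, $\cL\tilde w\ge0$ and $(c+A)\tilde w<0$, a contradiction. It remains to let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HJB}]
Put $D:=\nabla\Phi_s^+(x)-\nabla\Phi_s^-(y)$ and $\Theta:=\frac12\langle D,e\rangle$. Let $D^\perp$ be the component of $D$ orthogonal to $e$.

On functions of $x$ alone, $\cL$ acts as $\frac12\Delta-\nabla\Phi^+_s\cdot\nabla$, and similarly on functions of $y$ alone. The components of $\nabla\Phi^\pm$ solve the linearised equation in \eqref{eq:HJB}. Hence
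\[
(\partial_s-\cL)D=0,\qquad(\partial_s-\cL)[O_s^+(x)-O_s^-(y)]=0 .
\]
The vector $e$ is locally constant along the $N$ lines that define the second-order part of $\cL$. Its derivative along the drift is $-D^\perp/(2r)$. Therefore
\begin{equation}\label{eq:Theta}
(\partial_s-\cL)\Theta=\frac{|D^\perp|^2}{4r}\ge0 .
\end{equation}
The function $r$ is constant along $(e_l,e_l)$ and has unit speed along $(e,-e)$. Its derivative along the drift is $-\Theta$. So $\cL[\zeta(r)]=\frac12\zeta''(r)-\Theta\zeta'(r)$ for every smooth $\zeta$. If $\zeta$ solves $\partial_s\zeta=\frac12\zeta''-\bar\Phi'\zeta'$, this gives
\begin{equation}\label{eq:radial}
(\partial_s-\cL)[\zeta_s(r)]=W\,\zeta_s'(r),\qquad W:=\Theta-\bar\Phi_s'(r).
\end{equation}

We first take $\zeta=\bar\Phi'$. By \eqref{eq:Theta} and \eqref{eq:radial},
\[
\big(\partial_s-\cL+\bar\Phi_s''(r)\big)W\ge0 .
\]
The coefficient $\bar\Phi''$ is bounded, $W$ has linear growth, and $W\ge0$ at $s=0$. By continuity, \eqref{eq:diag} also holds at $s=0$. Since $W\ge-\frac12|D|-\bar\Phi_s'(r)$, it gives $\liminf W\ge0$ on the diagonal. Lemma \ref{lem:max} shows that $W\ge0$.

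We then take $\zeta=\bar O$. The function $\tilde W:=\bar O_s(r)-\frac12[O_s^+(x)-O_s^-(y)]$ satisfies
\[
(\partial_s-\cL)\tilde W=W\,\bar O_s'(r)\ge0 .
\]
It has linear growth, and it is non-negative at $s=0$ and on the diagonal. Lemma \ref{lem:max} shows that $\tilde W\ge0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:two}]
Put $p:=p^+(u)$ and $p':=1-p^-(-u)$. For $g\in[-u,u]$,
\begin{align*}
e^u\nu_1^++e^{-u}\nu_{-1}^+&=e^{g-u}\big(e^g\nu_1^++e^{-g}\nu_{-1}^+\big)+\big(1-e^{2(g-u)}\big)e^u\nu_1^+,\\
e^{-u}\nu_1^-+e^u\nu_{-1}^-&=e^{-g-u}\big(e^g\nu_1^-+e^{-g}\nu_{-1}^-\big)+\big(1-e^{-2(g+u)}\big)e^u\nu_{-1}^- .
\end{align*}
After normalisation, the last terms have weights $p(1-e^{2(g-u)})$ and $p'(1-e^{-2(g+u)})$. The first weight vanishes at $g=u$, and the second at $g=-u$. So they take a common value $t$ at some $g$. This proves \eqref{eq:mixture}, and
\begin{equation}\label{eq:t1}
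(1-t/p)(1-t/p')=e^{-4u}.
\end{equation}

The log-odds of $p^+(g)$ and of $p^-(g)$ are both of the form $2g$ plus a constant. Call their difference $2\delta$. For the value of $g$ at which they equal $\delta$ and $-\delta$, the assumption reads $\tanh(\delta/2)\le m$. Hence $e^{-\delta}\ge(1-m)/(1+m)$. By the definition of $\delta$, we also have
\begin{equation}\label{eq:t2}
\frac{1-p}{p}\cdot\frac{1-p'}{p'}=e^{-4u-2\delta}.
\end{equation}
Now $(1-t/p)+t(1-p)/p=1-t$, and the same holds for $p'$. By \eqref{eq:t1}, \eqref{eq:t2} and the Cauchy-Schwarz inequality,
\[
e^{-2u}+te^{-2u-\delta}=\sqrt{\Big(1-\frac tp\Big)\Big(1-\frac t{p'}\Big)}+\sqrt{\frac{t(1-p)}p\cdot\frac{t(1-p')}{p'}}\le1-t .
\]
Thus $t\le(1-e^{-2u})/(1+e^{-2u-\delta})\le\bar t$.
\end{proof}

\appendix

\section{Regularity and approximation}\label{app}

The constants in this appendix may depend on the whole finite system. None of them enters the final inequalities.

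\subsection{Regularity of the flow at one site}

\begin{lemma}\label{lem:reg}
The three pairs defined in Step 1 of the proof of Theorem \ref{thm:profile} satisfy Assumption \ref{ass:reg}, with the initial values stated there.
\end{lemma}

\begin{proof}
We treat $(\Phi^+,O^+)$ and drop the superscript. The other two pairs are handled in the same way.

We first recall a covariance bound, see \cite{BP25}. Let a potential be the sum of a $k'$-convex function and an $L$-Lipschitz function, with $k'>0$ and Lipschitz gradients. Run the Langevin dynamics for this potential and for its convex part, with the same starting point and the same noise. The two trajectories stay within distance $L/k'$. By the Brascamp-Lieb inequality \cite{BL76}, the covariance of the Gibbs measure is thus at most $(k'^{-1/2}+L/k')^2\Id$. This bound is unaffected by adding linear or convex terms.

Hence the measures $\mu_{s,x}$ have uniformly bounded covariances, and so do the systems on $\Lambda\setminus\{v\}$ in arbitrary fields. It follows that $\nabla^2\log Z$ is bounded, so that $\nabla H$ is $C_0$-Lipschitz for some $C_0>0$. It also follows that the conditional expectation $O_0$ is Lipschitz.

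Under $\mu_{s,x}$, the spin $\sigma_v$ has density proportional to $\exp[-H(\xi)-|\xi-x|^2/(2s)]$. Therefore
\[
O_s=\frac{\gamma_s*(O_0e^{-H})}{\gamma_s*e^{-H}},\qquad\nabla\Phi_s(x)=\mu_{s,x}[\nabla H(\sigma_v)],\qquad\nabla^2\Phi_s(x)=\frac{\Id}s-\frac{\Cov_{\mu_{s,x}}(\sigma_v)}{s^2}.
\]
Smoothness for $s>0$ and the equations \eqref{eq:HJB} follow from the heat equation.

For $s\le1/(2C_0)$, the Cram\'er-Rao and Brascamp-Lieb inequalities place the covariance of $\sigma_v$ between $(s^{-1}+C_0)^{-1}\Id$ and $(s^{-1}-C_0)^{-1}\Id$. Thus $\|\nabla^2\Phi_s\|\le2C_0$. For larger $s$, the Hessian is bounded by the uniform covariance bound.

For small $s$, uniform log-concavity also gives $\mu_{s,x}[|\sigma_v-x|]\le C(\sqrt s+s|\nabla H(x)|)$. Hence $\nabla\Phi_s\to\nabla H$ and $O_s\to O_0$ locally uniformly as $s\to0$. In particular, $\nabla\Phi$ has linear growth, uniformly on $[0,S]$. By \eqref{eq:mean} and the covariance bound, so does $\mu_{s,x}[|\sigma_v|]$, and therefore so does $O$.
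\end{proof}

\subsection{Approximation of admissible potentials}

\begin{lemma}\label{lem:Moreau}
It is enough to prove Theorem \ref{thm:profile} when all $\nabla V_i$ and $\bar V_i'$ are Lipschitz.
\end{lemma}

\begin{proof}
Let $V=V_1+V_2$ be admissible, with $V_1$ $k$-convex and $V_2$ $L$-Lipschitz. Then $V$ is semiconvex. For small $\varepsilon>0$, the minimum in
\[
V^\varepsilon(x):=\min_\xi\Big[V(\xi)+\frac{|x-\xi|^2}{2\varepsilon}\Big]
\]
is attained at a unique point $Px$. The map $P$ is Lipschitz, $x=Px+\varepsilon\nabla V(Px)$, and $\nabla V^\varepsilon(x)=(x-Px)/\varepsilon$. In particular, $\nabla V^\varepsilon$ is Lipschitz.

Let $P_1$ be the corresponding map for $V_1$, which is $1$-Lipschitz. Since $Px=P_1(x-\varepsilon\nabla V_2(Px))$, we have $|Px-P_1x|\le\varepsilon L$. So $V^\varepsilon-V_1^\varepsilon$ is $L$-Lipschitz, with Lipschitz gradient. As $V_1^\varepsilon$ is $k/(1+\varepsilon k)$-convex, $V^\varepsilon$ is admissible for small $\varepsilon$.

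Let $\bar V$ be an admissible model for $V$, and let $\bar P$ be the inverse of the increasing odd map $z\mapsto z+\varepsilon\bar V'(z)$. For $x\ne y$, put $z:=|Px-Py|/2$. By Definition \ref{def:model},
\[
4rz\ge\langle x-y,Px-Py\rangle\ge4z^2+4\varepsilon z\bar V'(z).
\]
Hence $z\le\bar Pr$, and
\[
\tfrac12\langle\nabla V^\varepsilon(x)-\nabla V^\varepsilon(y),e\rangle\ge\frac{r-z}\varepsilon\ge\frac{r-\bar Pr}\varepsilon=(\bar V^\varepsilon)'(r).
\]
So $\bar V^\varepsilon$ is a model for $V^\varepsilon$. As $\varepsilon\downarrow0$, these potentials increase to $\bar V$ and $V$. The Gibbs weights have Gaussian tails for each fixed small $\varepsilon$, so both sides of \eqref{eq:mainV} converge by dominated convergence.
\end{proof}

\end{document}
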